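\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\bn}{\mathbf n}
\newcommand{\bx}{\mathbf x}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\newcommand{\hc}{\hat\chi}
\newcommand{\hG}{\hat G}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\numberwithin{equation}{section}
\allowdisplaybreaks
\title[Rigidity of nearly hemispherical caps]{Scalar curvature rigidity of nearly hemispherical caps\\ with arbitrary fill-ins}
\author{Claude}
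\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
There is an absolute constant $C_*$ such that the cap of radius $r$ in the unit sphere $\Sph^n$ is scalar curvature rigid whenever $\cos r\ge C_*/\sqrt n$. The competitors are all compact connected Riemannian manifolds with the boundary metric of the cap. They need not be spin, orientable, or close to the round metric. In particular, the rigidity radius tends to $\pi/2$ as $n\to\infty$, whereas the earlier lower bounds for it tend to zero.
\end{abstract}
\maketitle

\section{Introduction}

Denote by $D_r$ the closed geodesic ball of radius $r\in(0,\pi/2)$ in the unit sphere $\Sph^n$, $n\ge3$. A \emph{fill-in} of $D_r$ is a smooth compact connected Riemannian manifold $(M^n,g)$ with boundary $\Sigma$ such that
\begin{equation}\label{eq:fill}
 (\Sigma,g_\Sigma)\cong\partial D_r,\qquad R_g\ge n(n-1),\qquad H_g\ge(n-1)\cot r .
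\end{equation}
Here $H_g$ is the trace of the second fundamental form for the outward normal. Let $r_*(n)$ be the supremum of the radii up to which every oriented fill-in is isometric to the cap.

Min-Oo \cite{MinOo} conjectured rigidity for the hemisphere. The counterexamples of Brendle--Marques--Neves \cite{BMN} are round near the equator, so $r_*(n)<\pi/2$ for every $n$. For metrics near the round one, Brendle--Marques \cite{BM} proved rigidity when $\cos r\ge2/\sqrt{n+3}$. Cox--Miao--Tam \cite{CMT} enlarged this range, and Gong--Wei \cite{GW} reached every $r<\pi/2$, with a neighborhood depending on $r$.

Much less is known without a closeness assumption. Zhang--Zhao \cite{ZZ} proved that $r_*(n)>0$, settling a conjecture recorded in \cite[\S3.12.2]{Gromov}. The radius they state is about $2^{-64n^2}/n$. For spin fill-ins, Mondal--Yau \cite{MY} proved rigidity when $n(1-\cos r)\le1/220$, and when $n(1-\cos r)\le3/4$ for large $n$. They left open whether the resulting order $n^{-1/2}$ of the radius is sharp. We show that it is the distance from $r_*(n)$ to $\pi/2$ that is at most of this order.

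\subsection{Main result}

\begin{theorem}\label{thm:main}
There is an absolute constant $C_*$ with the following property. If $\cos r\ge C_*/\sqrt n$, then every fill-in of $D_r\subset\Sph^n$, orientable or not, is isometric to $D_r$.
\end{theorem}

\begin{remark}
In the normalization of \cite[Theorem~1.1]{ZZ}, where the boundary is the unit sphere, the admissible scalar curvature rises from $2^{-128n^2}$ to $(n-1)(n-C_*^2)$. The hemisphere corresponds to $(n-1)n$.

Our range is that of the local theorem of Brendle--Marques, up to the value of the constant. We have not computed $C_*$, and Theorem~\ref{thm:main} is empty for $n\le C_*^2$. We do not determine $r_*(n)$ in any dimension, and we do not prove that the rate $n^{-1/2}$ is optimal.
\end{remark}

\begin{corollary}\label{cor:main}
There is an absolute constant $c_*>0$ such that
\[
 \arctan(c_*\sqrt n)\le r_*(n)<\pi/2\qquad\text{for all }n\ge3 .
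\]
In particular, $\inf_nr_*(n)>0$ and $r_*(n)\to\pi/2$.
\end{corollary}

\begin{proof}
If $n\ge2C_*^2$ and $\tan r\le\sqrt n/(2C_*)$, then Theorem~\ref{thm:main} applies. The finitely many remaining dimensions are covered by \cite[Corollary~1.3]{ZZ}. The upper bound is from \cite{BMN}.
\end{proof}

\subsection{Proof strategy}

The argument of \cite{ZZ} compares two integrals. Ours is pointwise, which lets us keep every constant independent of $n$. We attach a round collar to $M$ and pass to the metric cone, as in the proof of Llarull's theorem for nonspin manifolds by Wang--Wang--Xie--Zhu \cite{WWXZ}. We then construct data on this cone that violate an obstruction of Llarull type, Proposition~\ref{prop:cone}.

The data come from graph deformations $g\mapsto g+dy^2$. Their curvature identity and their capillary regularization go back to Schoen--Yau \cite{SY}; for weighted versions with a fixed measure see Wang--Zhu \cite{WZhu}. The idea of using graphs to produce coordinates with controlled Hessians is due to Wang--Zhang \cite{WZ}, and it also underlies \cite{ZZ}. We apply a long sequence of graphs of very small slope. This yields a Lipschitz map to $\R^{n+1}$, a function $\chi$ measuring its failure to be an isometry, and a gain $G$ in curvature that controls $d\chi$.

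The errors linear in the perturbation combine into a divergence, as one expects from the static potential used in \cite{BM}. One of them, a volume defect, can be as large as $\sqrt{n\chi}$, and it is controlled by one more graph. The remaining errors have size $n\chi$. They are absorbed by a potential of size $\sqrt n\,\chi$, in the spirit of $\mu$-bubbles \cite{Gromov} and shielding \cite{LUY}. This potential costs $O(n\chi)$ and a fraction of $G$, and it gains a multiple of $n^{3/2}\chi\cos r$. That is the origin of the condition $\cos r\ge C_*/\sqrt n$.

\subsection{Notation and organization}

For a metric $g$, a one-form $Z$, and the outward unit normal $N$, put
\[
 R_Z=R_g-2\dv Z-|Z|^2,\qquad H_Z=H_g+Z(N).
\]
For a measure $\mu=e^f\,dV_g$ we write $R_\mu(g)$ and $H_\mu(g)$ for the case $Z=df$, and $\dv_\mu$ for the divergence with respect to $\mu$. The Hilbert--Schmidt, operator, and trace norms are $|\cdot|$, $\|\cdot\|$, and $|\cdot|_1$. The coordinates on $\R^{n+1}$ are $x_0,\dots,x_n$, and caps are centered at $e_0$.

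A \emph{cone metric} has the form $dr^2+r^2\gamma$ over a compact link, and \emph{degree} of a function refers to its homogeneity. In Sections~\ref{sec:found}--\ref{sec:point}, $r$ denotes this radial function. Adding $dy^2$, with $y$ of degree one, gives another cone metric. Three such metrics are used.
\begin{center}\small
\begin{tabular}{@{}ll@{}}\toprule
Metric & Definition\\\midrule
$g_0$ & The cone $d\rho^2+\rho^2g$ over the fill-in with its collar.\\
$h$ & A constant multiple of $g_0+\sum dy_\beta^2$, after the iterated graphs.\\
$\hat h$ & $h+dp^2$, after the last graph.\\\bottomrule
\end{tabular}
\end{center}
Section~\ref{sec:found} proves the obstruction. Section~\ref{sec:coord} constructs $h$, and Section~\ref{sec:point} proves the pointwise estimate. Section~\ref{sec:eq} deduces rigidity.

\section{Analytic foundations}\label{sec:found}

\subsection{The external input}

We use the cube inequality of Bi--Zhu \cite[Theorem~B]{BZ}, which holds in all dimensions without a spin assumption. Let $\Omega^m$ be compact and oriented, with a smooth metric and a smooth positive measure $\mu$. Suppose it has a smooth map of nonzero degree to $[-1,1]^m$ that takes boundary to boundary. If $d_i$ is the distance between the preimages of the $i$th pair of opposite faces, then
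\begin{equation}\label{eq:cube}
 \min R_\mu\le8\pi^2\sum d_i^{-2}.
\end{equation}
This follows from the case $\lambda=-1$ of their theorem, for which their weighted curvature is at least $R_\mu$.

\subsection{One graph deformation}

Fix a measure $\mu$. For a metric $g$ and a function $y$, put
\begin{gather*}
 \bar g=g+dy^2,\qquad \phi=(1+|dy|^2)^{-1/2},\qquad \nu=\phi\nabla y,\qquad A=\phi\nabla^2y,\\
 Y=-\dv_\mu\nu,\qquad G=|A|_{\bar g}^2+|A(\nu,\cdot)|_{\bar g}^2 .
\end{gather*}
Direct differentiation gives
\begin{equation}\label{eq:basic}
 \bar g^{-1}=g^{-1}-\nu\otimes\nu,\quad \bar\nabla-\nabla=A\otimes\nu,\quad
 \nabla\nu=\bar g^{-1}A,\quad d\log\phi=-A(\nu,\cdot).
\end{equation}
Thus $G$ is the squared norm of $A$ with one index measured by $g$ and the other by $\bar g$. In particular, $|\nabla\nu|_g^2\le G$.

\begin{lemma}\label{lem:graph}
We have
\begin{equation}\label{eq:R}
 R_\mu(\bar g)=R_\mu(g)+G+Y^2-2\nu(Y).
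\end{equation}
On a boundary, write $\langle\nu,N\rangle=\sin\theta$ and $\tau=(\nu-N\sin\theta)/\cos\theta$. Then the inverse of the induced metric decreases by $\tau\otimes\tau$, and
\begin{equation}\label{eq:H}
 H_\mu(\bar g)\cos\theta=H_\mu(g)+Y\sin\theta-\tau(\theta).
\end{equation}
\end{lemma}

\begin{proof}
Let $H=\dv\nu$ and $\mu=e^fdV_g=e^f\phi\,dV_{\bar g}$. The Gauss and Jacobi equations of the graph, together with \eqref{eq:basic}, give
\begin{align*}
 R_{\bar g}&=R_g-2\Ric(\nu,\nu)+H^2-|A|_{\bar g}^2,&
 \bar\Delta\phi/\phi&=-|A|^2_{\bar g}-\Ric(\nu,\nu)-\nu(H),\\
 \bar\Delta f&=\Delta f-\nabla^2f(\nu,\nu)-H\nu(f),&
 \nu(\nu f)&=\nabla^2f(\nu,\nu)-\langle df,d\log\phi\rangle_{\bar g}.
\end{align*}
Substituting these in the definition of $R_\mu(\bar g)$ proves \eqref{eq:R}. The new unit normal is $\bar N=(N-\nu\sin\theta)/\cos\theta$. The boundary statements follow from $H_\mu(\bar g)=\dv_\mu\bar N$ and $\nu\otimes\nu+\bar N\otimes\bar N-N\otimes N=\tau\otimes\tau$.
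\end{proof}

\begin{lemma}\label{lem:exist}
Consider a cone with a homogeneous measure $\mu$. Let $F_1(x,y)$ and $F_2(x,y)$ be smooth and of degree $-1$ in $(x,y)$. Assume that $\partial_yF_1$ has a positive lower bound and $F_2$ is bounded over the link. Let $B$ be a smooth function of degree zero on the boundary, with $|B|\le1/10$. Then there is a smooth $y$ of degree one with
\[
 \dv_\mu\nu=F_1(\cdot,y)+\phi F_2(\cdot,y),\qquad\langle\nu,N\rangle=B .
\]
The same holds on a closed manifold, without homogeneity.
\end{lemma}

\begin{proof}
By Leray--Schauder theory and the H\"older gradient estimate for conormal problems \cite{Lie}, it suffices to bound $y$ in $C^1$, uniformly as $F_2$ and $B$ are scaled to zero.

Choose $\psi>0$ of degree one with $N\psi>|d\psi|/2$ on the boundary. A large maximum of $y/\psi$ cannot occur on the boundary. At an interior maximum it forces $\dv_\mu\nu\le C$, and hence $F_1\le C$. The minimum is similar, so $y$ is bounded.

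For the gradient we follow Korevaar \cite{Kor}. Extend $BN$ to a vector field with norm of degree zero and at most $1/10$. Put $\omega=1-B\langle\nu,N\rangle$ and $\ell=\log(\omega/\phi)$. All norms in the rest of the proof refer to $\bar g$. Since $\nu(y)\ge0$ and $|\phi\nu|\le1$, the equation gives $\nu(H)\ge-C-C|d\log\phi|$ and $|dH|\le C(1+|A|)$. Therefore
\[
 |d\omega|\le\tfrac1{10}|A|+C,\qquad\bar\Delta\omega\ge-\tfrac1{10}|A|^2-C(1+|A|),
\]
and the Jacobi equation yields $\bar\Delta\ell\ge\frac14|d\ell|^2-C$. On the boundary, \eqref{eq:basic} gives
\[
 (1-B^2)\,d\ell(N-B\nu)=A(\nu-BN,N-B\nu)+O(1)=(\nu-BN)(B)+O(1)=O(1).
\]
Also $(N-B\nu)(y/r)=O(\phi)$ there. Let $\mathsf d$ be smooth of degree zero and equal to the link distance near the boundary. Choose $L_1$ large and then $L_2$ large. The function $\ell+L_1\mathsf d+L_2y/r$ then has no maximum, interior or on the boundary, at which $\phi$ is small. This bounds $|dy|_g$. On a closed manifold take $\psi=r=1$.
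\end{proof}

\subsection{An obstruction with a vector potential}

For spin manifolds, inequalities of the next kind are usually obtained from a Callias operator.

\begin{lemma}\label{lem:vector}
Let $\Omega^m$ be an oriented Riemannian manifold without boundary. Let $Y:\Omega\to\R^m$ be smooth, proper, and of nonzero degree, with $|dY|=o(|Y|^2)$ at infinity. Then there is no continuous $\delta>0$ on $\Omega$ such that
\[
 \int4|dv|^2+(R+|Y|^2-2|dY|_1-\delta)v^2\ge0\qquad\text{for all }v\in C_c^\infty(\Omega).
\]
\end{lemma}

\begin{proof}
Suppose $\delta$ exists. After multiplying $Y$ by a constant slightly larger than one, we may assume that $\delta/(1+|Y|^2)$ has a positive lower bound. Fix a large $L$ and let $\Omega'=\{|Y|_\infty\le3L\}$. The Dirichlet ground state $v$ of a larger domain gives a measure $\mu=v^2dV$ with $R_\mu+|Y|^2-2|dY|_1\ge\delta$ on $\Omega'$. Extend all data from a neighborhood of $\Omega'$ to a closed manifold.

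Fix small $\epsilon,\tau>0$. For any $L_i>0$ there is a smooth odd function $\omega_i$ which vanishes on $[0,L]$, equals $L_i$ on $[2L,\infty)$, and satisfies $0\le\omega_i'\le4(1+\omega_i^2/L^2)$. Perform $m$ successive graph deformations, solving
\[
 \dv_\mu\nu_i=-Y_i-\omega_i(Y_i)+\tau y_i .
\]
By \eqref{eq:basic}, $\sum\nu_i\otimes\nu_i\le g^{-1}$, so $\sum\nu_i(Y_i)\le|dY|_1$. The terms $\omega_i^2-2\omega_i'|dY_i|$ vanish for $|Y_i|\le L$ and are at least $-o(L^2)$ on $\Omega'$. Hence \eqref{eq:R} shows that the final metric has
\[
 R_\mu\ge\tfrac12\min_{\Omega'}\delta\qquad\text{on }\Omega'\cap\{|\tau y|_\infty\le\epsilon\},
\]
where $\epsilon$ is independent of $\tau$ and of the $L_i$.

Choose each $L_i$ large in terms of the preceding metric. On small balls centered on the face $Y_i=3L$, compare $y_i$ with $2\epsilon/\tau+\log(1-|x|^2/\varrho^2)$, where $\varrho$ is the radius. This barrier has bounded mean curvature, so $\tau y_i\ge2\epsilon$ on the face. Similarly $\tau y_i\le-2\epsilon$ on the opposite face. Thus $y$ has degree $\deg Y$ over the cube $[-\epsilon/\tau,\epsilon/\tau]^m$. Each $y_i$ is $1$-Lipschitz for the final metric. For small $\tau$, truncating $y$ to half this cube on a smooth subdomain contradicts \eqref{eq:cube}.
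\end{proof}

\subsection{The obstruction on a cone}

\begin{proposition}\label{prop:cone}
Consider a cone metric over a compact oriented manifold $X^n$ with boundary. Let $Z$ be a smooth dilation invariant one-form and $\Xi$ a smooth function of degree $-1$. Let $\Phi:X\to\Sph^n$ and $\bn:\partial X\to\Sph^n$ be smooth, with $\Phi\cdot\bn=0$ and $\bn_0\le-9/10$, and suppose that $\Phi$ has nonzero degree over $e_0$. Let $T$ be continuous of degree $-1$, with
\[
 T\ge\max\{|d\Phi|_1-\Xi\Phi_0-1/r,\ 5/r\}.
\]
Then the following two inequalities cannot both hold everywhere:
\begin{align}
 R_Z+\Xi^2-\tfrac12\Xi_+^2-2|d\Xi|&>T^2&&\text{on the cone},\label{eq:int}\\
 H_Z+\Xi\bn_0&>|d\bn|_1&&\text{on its boundary}.\label{eq:bdry}
\end{align}
\end{proposition}

\begin{proof}
Suppose they do. Extend $\bn$ near $\partial X$ as a unit vector orthogonal to $\Phi$. Let $\mathsf d$ be the link distance to $\partial X$. Let $\psi(\mathsf d)$ be $\mathsf d^{-2}$ times a nonincreasing cutoff supported in $\mathsf d<\delta$, so that $\psi\le\delta|\psi'|$. Put $Z'=Z+\psi\,d\mathsf d$ and $Y=r\Phi+\Xi e_0+\psi\bn/r$. At $r=1$,
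\[
 R_{Z'}=R_Z+2|\psi'|-\psi^2+2\psi(H_Z+O(\delta)),\qquad
 |d(\psi\bn/r)|_1\le|\psi'|+\psi(|d\bn|_1+O(\delta)),
\]
where $H_Z$ and $|d\bn|_1$ are evaluated on the boundary. Also $|d(r\Phi)|_1=1+r|d\Phi|_1$. Write $\ell=rT$. For small $\delta$ there is then $\delta_0>0$ such that
\[
 R_{Z'}+|Y|^2-2|dY|_1\ge r^2-2(\ell+2)+(\ell^2+\delta_0)r^{-2}+\tfrac12\Xi_+^2 .
\]

Let $\eta(r)$ increase from $0$ on $(0,r_1]$ to $1$ on $[r_0,\infty)$. Define $Z''$ by replacing the radial part of $Z'$ with $(-r+(\eta\ell-n+1)/r)\,dr$. A radial part $z\,dr/r$, with $z$ of degree zero, contributes $-(z^2+2(n-1)z)r^{-2}\le(n-1)^2r^{-2}$ to the curvature. Hence
\[
 R_{Z''}\ge R_{Z'}-r^2+2(\eta\ell+2)-(\eta^2\ell^2+2r\eta'\ell)r^{-2}.
\]
No derivative of $\ell$ occurs here. Taking $r_0$ and $\sup r\eta'$ small gives
\begin{equation}\label{eq:tip}
 R_{Z''}+|Y|^2-2|dY|_1\ge\bigl(\tfrac12\delta_0+25\cdot1_{r\le r_1}\bigr)r^{-2}+\tfrac12\Xi_+^2 .
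\end{equation}

Finally add $\epsilon r^{-3}\mathbf w$ to $Y$, where $\mathbf w=(\sqrt3e_1-e_0)/2$. Note that $\mathbf w\cdot\bn>0$. With $\theta=\epsilon r^{-2}$, the left side of \eqref{eq:tip} changes by at least
\[
 (\theta^2-\theta r\Xi_+-6\theta-2\epsilon)r^{-2}\ge-\tfrac12\Xi_+^2-(\min\{18,6\theta\}+2\epsilon)r^{-2}.
\]
It therefore remains at least $\delta_0/(4r^2)$ for small $\epsilon$. The new map $Y$ is proper on the open cone, $|dY|=o(|Y|^2)$ at infinity, and deleting $\Xi e_0$ is a proper homotopy. After this deletion, a large multiple of $e_0$ has no preimage near the tip. It has none in the boundary layer either, since $Y\cdot\bn\ge0$ there. So $\deg Y$ is the degree of $\Phi$ over $e_0$. Since $\int4|dv|^2+Rv^2\ge\int R_{Z''}v^2$, this contradicts Lemma~\ref{lem:vector}.
\end{proof}

On the flat cone over a cap, both inequalities become equalities for $Z=d\log(x_0|x|^{-n})$, $\Xi=-1/x_0$, $\Phi=x/|x|$, and the outward normal $\bn$. We imitate these data on a general fill-in.

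\section{Coordinates on the cone}\label{sec:coord}

This section and the next prove the following strict form of the theorem.

\begin{proposition}\label{prop:strict}
There is an absolute constant $\kappa\ge8$ with the following property. Let $n\ge\kappa^4$ and $c=\kappa/\sqrt n$. Let $(X^n,g)$ be smooth, compact and connected, with a boundary collar isometric to $\{c\le x_0\le7c\}\subset\Sph^n$, where $\partial X=\{x_0=c\}$. Then no smooth vector field $W$ on $X$ satisfies
\begin{equation}\label{eq:W}
 |W|\le1,\quad|\dv W|\le1,\quad\langle W,N\rangle>0,\quad R_g-n(n-1)>2\dv W+n|W|.
\end{equation}
\end{proposition}

Suppose that $W$ exists. If $X$ is not orientable, pass to its orientation cover. Identify each collar with the round one by an orientation preserving isometry.

We choose absolute constants in the following order: a small $a$, a small $\vartheta$, a large $\Lambda$, and a large $\kappa$. Note that $c\le1/\kappa$ and $1/c=\sqrt n/\kappa$. The symbol $C_0$ denotes numerical constants independent of these choices, and $C$ denotes constants depending only on $a$. Neither depends on $n$ or $X$. Last we take a large integer $K$, and $o(1)$ refers to $K\to\infty$ with $n$ fixed.

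Give the cone over $X$ the metric $g_0=d\rho^2+\rho^2g$ and the measure $\mu=\rho^{-n}dV_{g_0}$. The measure never changes. All objects are homogeneous, and we write formulas and estimates at $\rho=1$. For example, $R_\mu(g_0)=R_g-n(n-1)+n(n-2)$.

Over the collar we have Euclidean coordinates $x$, and we put $t=x_0/(c\rho)\in[1,7]$. Elsewhere set $t=\infty$. Let $\eta_j$ be a standard nonincreasing cutoff, equal to $1$ for $t\le j$ and to $0$ for $t\ge j+1$. Write $\eta=\eta_3$. We call $\{t\le2\}$ the \emph{outer region}.

\subsection{The iterated graphs}

Put
\[
 \eps^2=a/K,\qquad b_k=(1+k\eps^2)^{-1},\qquad b=b_K=(1+a)^{-1},\qquad s_k=\eps\sqrt{b_{k-1}b_k}.
\]
Then $s_k^2=b_{k-1}-b_k$. Write $\av f=\sum_ks_k^2f^k$, so that $\av1=ab$. Fix a smooth odd function $S$ with $0\le S'\le1$, equal to the identity on $[-2,2]$ and constant on $[3,\infty)$. On the boundary let $\bn^0=(cx-e_0)/\sqrt{1-c^2}$ be the Euclidean outward normal, and let $\bn^\flat=\bn^0\cdot dx$.

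Order the pairs $\beta=(k,\alpha)$, $1\le k\le K$, $0\le\alpha\le n$, lexicographically. Starting from $g_0$, perform one graph deformation for each $\beta$. Its function $y_\beta=\eps u^k_\alpha$ has degree one and solves
\begin{equation}\label{eq:steps}
\begin{gathered}
 \dv_\mu\nu_\beta=-ns_k\rho^{-2}q^k_\alpha,\qquad\bn^\flat(\nu_\beta)=s_k\bn^0_\alpha,\\
 q_\alpha^k=(1-\eta)\phi_\beta\,\rho S(u^k_\alpha/\rho)+\eta(5x_\alpha-4u_\alpha^k)-\eps u^k_\alpha .
\end{gathered}
\end{equation}
After step $\beta$, the squared norm of $\bn^\flat$ is $\Pi_\beta^2=1-\sum_{(l,\alpha)\le\beta}s_l^2(\bn_\alpha^0)^2\ge b$. So Lemma~\ref{lem:exist} applies at every step. On the flat cone, $u^k=x$ solves \eqref{eq:steps} up to a relative error $o(1)$.

Let $g^{(k)}$ be the metric after the steps with first index at most $k$, and put $h=b\,g^{(K)}$. From now on, norms and covariant derivatives refer to $h$ unless we indicate otherwise. By \eqref{eq:basic},
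\begin{equation}\label{eq:frame}
 \sum\nu_\beta\otimes\nu_\beta=g_0^{-1}-b\,h^{-1}.
\end{equation}
Define
\[
 G=\frac1b\sum G_\beta,\qquad U=\frac{\av u}{ab},\qquad\bar q=\frac{\av q}{ab},\qquad Z_\alpha=\frac1{ab}\sum_ks_k\nu_{(k,\alpha)} .
\]
Then $\dv_\mu Z_\alpha=-n\bar q_\alpha$. Over the collar put $v^k=u^k-x$ and $\bar v=U-x$.

\subsection{The defect}

Define $Q_k$ by $b_kg^{(k)}=h(Q_k\cdot,\cdot)$, and let $Q=Q_0$. Put $\Gamma(Q)=\tr(Q-1-\log Q)$ and $\chi_*=\Gamma(Q)$. We use the following functions of degree zero, of which $\chi_1$ is defined only over the collar:
\begin{align*}
 \chi_0&=\chi_*+\av{|d(u-U)|^2+n|u-U|^2}+n\bigl(\sqrt{1+|U|^2}-\sqrt2\bigr)^2,\\
 \chi_1&=\chi_*+\av{|dv|^2+n|v|^2},\qquad
 \chi=(1-\eta_2)\chi_0+\frac{\eta_4\chi_1}{1+(1-\eta_4)\chi_1}.
\end{align*}
Over the collar $\chi_0\le C\chi_1$, so $\chi_0\le C\chi$ everywhere. Also $\chi_1\le\chi$ for $t\le4$, with equality in the outer region. Finally put
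\[
 \bx=\rho\partial_\rho,\qquad\bt=\nabla\rho-\bx,\qquad\varpi=|d\rho|^2-1=d\rho(\bt).
\]

\begin{lemma}\label{lem:defect}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\|dU\|\le C$ and $|\nabla^2U|^2+\av{|\nabla^2u|^2}\le CG$. Over the collar, $\|dx\|\le2$ and $|\nabla^2x|^2\le CG$.
\item[(b)] $|Q_k-1|+|dU^TdU-1|+|\bt|\le C\sqrt{\chi_0}$. Over the collar, $\Gamma(Q_k)\le C_0\chi_1$ and $|\bt|^2\le C_0a\chi_1$.
\item[(c)] $|d\chi_*|\le C\sqrt{\chi_*G}$, and $|d\chi_i|\le C(\sqrt{\chi_iG}+\sqrt n\,\chi_i)$ for $i=0,1$.
\item[(d)] Where $\chi\le20$, all the intermediate metrics are uniformly equivalent to $h$, and
\[
 \sum_\beta|\nu_\beta-s_k\nabla U_\alpha|^2\le C\chi+o(1),\qquad|\nabla Z_0|^2\le CG .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map $y=(y_\beta)$ is $1$-Lipschitz for $g^{(K)}$. Its graph has second fundamental form $\sum A_\beta N_\beta$ with orthonormal normals $N_\beta$. Hence $\sum|\nabla^2y_\beta|^2\le C_0G$. Over the collar, $\nabla^2x=-\sum\nu_\beta(x)A_\beta$, and we use \eqref{eq:frame}.

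(b) We have
\begin{equation}\label{eq:Qk}
 Q_k=b_k\Bigl(Q+\eps^2\sum_{l\le k}(du^l)^Tdu^l\Bigr),\qquad Q_K=1,\qquad Q/2\le Q_k\le2 .
\end{equation}
In particular $|Q-1|^2\le C_0\chi_*$. Since $\|dy\|\le2$, replacing every $du^l$ by $dU$ changes the right side of \eqref{eq:Qk} by $O(\sqrt{\chi_0})$. The case $k=K$ bounds $dU^TdU-1$, and the bound for all $Q_k$ follows. Next, $\nabla\rho=Q\bx$ and $|\bx|^2\le C(1+\chi_0/n)$. Considering $\chi_0\le n$ and $\chi_0\ge n$ separately bounds $\bt$.

Over the collar we may instead replace $du^l$ by $dx$, for which $dx^Tdx=Q$. This gives $|Q_k-1|^2\le C_0\chi_1$. The eigenvalues of $Q_k$ below $1/4$ contribute at most $C_0\chi_*$ to $\Gamma(Q_k)$, since $Q_k\ge Q/2$. The last estimate follows from
\[
 h(\bt,\cdot)=-b\eps^2\sum_k(x\cdot dv^k+v^k\cdot du^k)
\]
and $1/n\le a$.

(c) By \eqref{eq:basic}, $d\chi_*=2\sum A_\beta(\cdot,(1-Q)\nu_\beta)$. Write $|\cdot|_\beta$ for the norm just before step $\beta$. It suffices to prove $\sum|(1-Q)\nu_\beta|_\beta^2\le C\chi_*$.

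Split the tangent space as $E'\oplus E''$, where $E'$ is spanned by the eigenvectors of $Q$ with eigenvalue at most $1/2$. Then $(1-Q)\nu=\nu'+B\nu$, where $\nu'$ is the component in $E'$, and $B=-Q$ on $E'$ and $B=1-Q$ on $E''$. By \eqref{eq:frame}, $\sum|B\nu_\beta|^2\le\tr(B^2Q^{-1})\le C\chi_*$.

The splitting is $g_0$-orthogonal, and all the metrics are uniformly equivalent on $E''$. So the projection to $E''$ is uniformly bounded in every intermediate metric. Thus $|\nu_\beta'|_\beta$ is bounded by a constant times the norm of $\nu_\beta$ in the quotient by $E''$. The square of this quotient norm is at most the increase of the logarithmic determinant of the quotient metric at step $\beta$. The total increase is $\log\det(bQ|_{E'})^{-1}\le C\chi_*$. This proves the first estimate.

The other terms of $\chi_i$ are estimated by (a). For the last term of $\chi_0$ we need $|d\sqrt{1+|U/\rho|^2}|\le C\sqrt{\chi_0}$. This follows from (a) when $\chi_0\ge1$. When $\chi_0\le1$, it follows from $U\cdot dU=h(dU^TdU\bx,\cdot)=d\rho+O(\sqrt{\chi_0})$.

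(d) A bound for $\chi_*$ gives a positive lower bound for $Q$, and hence the equivalence of the metrics. Within the $k$th round the metric changes by at most $C\delta_k$, where $\delta_k=\sum_\alpha|dy_{(k,\alpha)}|^2$ and $\sum\delta_k\le Cn$. Also $1-\phi_\beta\le C\delta_k$. Hence $\nu_\beta=s_kQ_{k-1}^{-1}\nabla U_\alpha$ up to errors whose squares sum to at most $C\chi+Cn\eps^2\sum(\delta_k+\eps^2)^2$. Now apply (b). Finally,
\[
 \nabla\nu_\beta=\nabla^{\beta}\nu_\beta+\sum_{\gamma\ge\beta}A_\gamma(\cdot,\nu_\beta)\nu_\gamma,
\]
where $\nabla^\beta$ is the connection before step $\beta$. The partial sums defining $Z_0$ are bounded, so \eqref{eq:frame} gives $|\nabla Z_0|^2\le CG$.
\end{proof}

Put $\chi^\flat=\chi_1/(1+\chi_1)$. Differentiating $\chi$, and treating $\eta_4\ge1/2$ and $\eta_4\le1/2$ separately, gives
\begin{equation}\label{eq:dchi}
 |d\chi|\le C(\sqrt{\chi G}+\sqrt n\,\chi)+Cc^{-1}(\chi^2+\chi^\flat)1_{4\le t\le5}.
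\end{equation}

\subsection{Curvature of the deformed cone}

Define
\begin{gather*}
 \Psi=U-\eta\bar v,\qquad w=4a\eta\bar v,\qquad\sigma=|\Psi|^2/\rho^2-1,\qquad
 \lambda=\tfrac12(\tr Q-|d\Psi|^2+n\sigma).
\end{gather*}
We call $\lambda$ the \emph{volume defect}. For $t\le3$ we have $\Psi=x$ and $\sigma=\lambda=0$. Since $|d\eta|\le C/c$, we have
\begin{equation}\label{eq:w}
 |d\Psi-dU|^2+|dw|^2+n|w|^2\le C\chi,\qquad |dw|^2+n|w|^2\le C_0a\chi\quad(t\le2).
\end{equation}
For a map $z$ of degree one to $\R^{n+1}$, put $\mathsf e(z)=|dz|^2-n-1$ and
\[
 \mathcal L(z)=\mathsf e(\Psi)+2\langle d\Psi,dz\rangle-(n+2)(\sigma+2\Psi\cdot z)-2\varpi .
\]

\begin{lemma}\label{lem:state}
We have
\[
 R_\mu(h)\ge\frac{R_g-n(n-1)}b+G+n(n-2)+n\mathcal L(w)+\frac{2n}b(\lambda+\sigma)+\mathcal R-o(1)(1+\chi+G),
\]
where $\mathcal R=3n\chi$ in the outer region and $\mathcal R=-Cn\chi$ elsewhere.
\end{lemma}

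\begin{proof}
We omit terms of size $o(1)(1+\chi+G)$. Put $\xi_\beta=\nu_\beta(\rho)$, so that $\sum\xi_\beta^2=1-b|d\rho|^2$. Summing \eqref{eq:R} gives
\begin{multline}\label{eq:sum}
 bR_\mu(h)=R_\mu(g_0)+bG+n(n+2)\av{|q|^2}+2n(1-b|d\rho|^2)\\
 -2n\sum(\xi_\beta-s_kq_\alpha^k)^2-2n\sum s_k\nu_\beta(q^k_\alpha).
\end{multline}

\emph{Two trace identities.} Put $I(f)=2ab(n+1)-\tr(Q-1)+ab\,\mathsf e(f)$ and $L_\beta=-2\log\phi_\beta$. Then
\[
 \phi_\beta\nu_\beta(y_\beta)=1-\phi_\beta^2\le L_\beta\le\phi_\beta^{-1}-\phi_\beta=\nu_\beta(y_\beta).
\]
The sum of $L_\beta$ over the rounds after the $k$th is
\[
 D_k=(n+1)\log(b_k/b)+\Gamma(Q_k)-\tr(Q_k-1),\qquad\text{and}\qquad\tr(Q_k-1)=-b_k\eps^2\sum_{l>k}\mathsf e(u^l).
\]
Summation by parts gives $\sum b_{k-1}L_\beta=D_0-\av{D_k}$. Moreover $\sum_{k<l}s_k^2b_k=(1-b_l^2)/2+O(\eps^2)$ and $D_0\le C(n+\chi)$. It follows that
\begin{equation}\label{eq:trace1}
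 2\sum\frac{s_k}\eps L_\beta=I(U)+\av{|d(u-U)|^2}+2\chi_*-2\av{\Gamma(Q_k)} .
\end{equation}
Over the collar, \eqref{eq:frame} gives
\begin{equation}\label{eq:trace2}
 2\sum s_k\nu_\beta(x_\alpha)=I(x)-\mathcal M,\qquad\mathcal M=\sum|\nu_\beta-s_k\partial_\alpha|_{g_0}^2 .
\end{equation}
The term $-\eps u$ in $q$ contributes with a favorable sign to the last sum in \eqref{eq:sum}. Its other contributions are among the omitted terms.

\emph{The outer region.} Here $q=x-4v$. Since $\av{\Gamma(Q_k)}\le C_0a\chi$, the trace identities give
\[
 2\sum s_k\nu_\beta(q_\alpha^k)\le I(x)-2b\langle dx,dw\rangle-5\mathcal M-4\av{|dv|^2}-8\chi_*+C_0a\chi .
\]
We also have
\[
 \av{|q|^2}=b(a-2x\cdot w)+16\av{|v|^2},\qquad2\sum(\xi_\beta-s_kq^k_\alpha)^2\le4\mathcal M+64\av{|v|^2}.
\]
For small $a$, the quadratic terms contribute at least $3n\chi$ to \eqref{eq:sum}.

\emph{The remaining region.} The truncation $S$ acts only when $|u^k|>2$, and $\av{|u|^21_{|u|>2}}\le C\chi/n$. Also $\sum s_k^2(1-\phi_\beta)^2\le\eps^2D_0$. Hence
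\begin{equation}\label{eq:q}
 \av{|q|^2}=b(a+a\sigma-2\Psi\cdot w)+O(\chi/n),\qquad\bar q=\Psi-w/a+O(\chi/n).
\end{equation}
For every covector $\omega$ with $|\omega|_{g_0}\le1$ we have
\begin{equation}\label{eq:cov}
 \sum\bigl(\omega(\nu_\beta)-s_k\langle\omega,dU_\alpha\rangle\bigr)^2\le C\chi .
\end{equation}
This follows from Lemma~\ref{lem:defect}(d) when $\chi\le1$, and from \eqref{eq:frame} otherwise. Taking $\omega=d\rho$ gives $\sum(\xi_\beta-s_kq^k_\alpha)^2\le C\chi$.

Now differentiate $q$. Since $|\nu_\beta(\phi_\beta)|\le\sqrt{L_\beta G_\beta}$, the derivatives of $\phi_\beta$ contribute at most $C\eps\sqrt{D_0G}$. Next,
\[
 \nu_\beta\bigl(\rho S(u_\alpha^k/\rho)\bigr)\le\nu_\beta(u_\alpha^k)+C|\xi_\beta|1_{|u^k_\alpha|>2},
\]
and the last term contributes $O(\chi)$ by \eqref{eq:cov}. The derivative of $\eta$ is evaluated by \eqref{eq:cov} as well. With \eqref{eq:trace1} and \eqref{eq:trace2} we obtain
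\begin{align*}
 2\sum s_k\nu_\beta(q_\alpha^k)&\le(1-5\eta)I(U)+5\eta I(x)-10ab\langle dU,\bar v\otimes d\eta\rangle+C\chi\\
 &\le I(\Psi)-2b\langle d\Psi,dw\rangle+C\chi .
\end{align*}
In both regions, substitute in \eqref{eq:sum} and use $\tr(Q-1)=2\lambda+\mathsf e(\Psi)-n\sigma$.
\end{proof}

For $f$ of degree one write $Df=d(f/\rho)$. Let $|\cdot|_\partial$ be the norm induced by $h$ on the boundary, and put $\mathsf k=c/\sqrt{1-c^2}$.

\begin{lemma}\label{lem:H}
The covector $\bn^\flat$ has unit length for $h$, and
\[
 H_\mu(h)\ge\tfrac12\mathsf k\,(n-1+|Dx|_\partial^2)-n\,\bn^0\cdot w-o(1)(1+\chi).
\]
\end{lemma}

\begin{proof}
The final value of $\Pi_\beta^2$ is $b$, which proves the first assertion. At step $\beta$, the norm of $\bn^\flat$ is multiplied by $\cos\theta_\beta$, and $\Pi_\beta\,d\theta_\beta=s_k\,d\bn^0_\alpha+O(\eps^3)$. So \eqref{eq:H} telescopes to
\[
 bH_\mu(h)=(n-1)\mathsf k+nab\,\bn^0\cdot\bar q-\sum s_k\tau_\beta(\bn_\alpha^0)+o(1).
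\]
On the boundary $d\bn^0=\mathsf k\,Dx$ has rank $n-1$. Therefore
\[
 \frac2{\mathsf k}\sum s_k\tau_\beta(\bn^0_\alpha)\le ab(n-1)+\sum|Dx(\tau_\beta)|^2=(1+ab)(n-1)-b|Dx|^2_\partial .
\]
Finally use $1-ab=b$ and $\bar q=x-w/a-\eps U$.
\end{proof}

\section{The pointwise estimate}\label{sec:point}

\subsection{The last graph}

By Lemma~\ref{lem:exist}, there is a function $p$ of degree one whose graph over $h$ satisfies
\[
 \dv_\mu\nu=-\sqrt n\,(\vartheta\lambda-\tilde p)/\rho,\qquad\tilde p=40\sqrt n\,p/\rho,\qquad\bn^\flat(\nu)=0 .
\]
Put $\hat h=h+dp^2$, and let $r$ be its radial function. By \eqref{eq:H}, $H_\mu(\hat h)=H_\mu(h)$, and $\bn^\flat$ is still a unit covector. Let $\hG$ be the sum of $G$ and the gain of this step, and put $\hc=\chi+\tilde p^2+40|\nu|^2$. Since $|dp|_{\hat h}=|\nu|$, estimate \eqref{eq:dchi} gives
\begin{equation}\label{eq:dhc}
 |d\hc|_{\hat h}\le C\bigl(\sqrt{\hc\hG}+\sqrt n\,\hc\bigr)+Cc^{-1}(\chi^2+\chi^\flat)1_{4\le t\le5}.
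\end{equation}

Call a term \emph{negligible} if, for any prescribed $\delta>0$, it is bounded by
\begin{equation}\label{eq:neg}
 \delta(\hG+\vartheta^2n\lambda^2+n\hc)+C'n(\hc+\hc^2)1_{t>2}+o(1)
\end{equation}
once $a$, $\vartheta$ and $1/\kappa$ are chosen small in this order. Here $C'$ may depend on $\delta$, $a$ and $\vartheta$, but not on $\Lambda$, $\kappa$ or $n$. We write $\gtrsim$ and $\simeq$ for inequality and equality up to negligible terms. Examples of negligible terms are $C_0\sqrt a\,n\hc$, $C\vartheta\hG$, and $C(\hG+n\lambda^2+n\hc)/\kappa$.

The derivative of $\lambda$ is too large to be estimated by $\hG$, and we use an identity instead. For any vector field $V$,
\begin{multline}\label{eq:kin}
 V\lambda=\dv_\mu V-\langle d\Psi,d(V\Psi)\rangle+n\Psi\cdot V\Psi\\
 -n\sigma V\rho+\langle d\Psi^Td\Psi-1,\nabla V\rangle+\tfrac12V\chi_* .
\end{multline}
This follows from the three formulas
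\begin{gather*}
 \tr(Q-1)=\chi_*+\log\det Q,\qquad\dv_\mu V=\dv V+\tfrac12V\log\det Q-nV\rho,\\
 \tfrac12V|d\Psi|^2=\langle d\Psi,d(V\Psi)\rangle-\langle d\Psi^Td\Psi,\nabla V\rangle .
\end{gather*}

Let $\mathcal T$ be a smooth radial map of $\R^{n+1}$ into the closed ball of radius $1/10$. We take it to be the identity on the ball of radius $1/20$ and the radial projection outside the unit ball. We apply it to maps of degree one by the rule $f\mapsto\rho\mathcal T(f/\rho)$. From now on put
\[
 V=(1-\eta_2)\nu,\qquad z'=\frac{\vartheta\rho}{\sqrt n}\bigl((1-\eta)VU+\eta Vx-V(\eta)\mathcal T\bar v\bigr),\qquad z=\mathcal Tw+z' .
\]
Thus $z'=\vartheta\rho V\Psi/\sqrt n$ unless $|\bar v|\ge1/20$ and $3\le t\le4$. In that case $\chi\ge n/C$.

\begin{lemma}\label{lem:last}
We have
\begin{multline*}
 R_\mu(\hat h)\gtrsim\frac{R_g-n(n-1)}b+\hG+\tfrac12\vartheta^2n\lambda^2+n\hc+n(n-2)+n\mathcal L(z)\\
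 +\frac{2n}b(\lambda+\sigma)+2n\Psi\cdot z'-2\vartheta\sqrt n\dv_\mu V .
\end{multline*}
\end{lemma}

\begin{proof}
Besides its gain, the last step adds to the curvature
\[
 n(\vartheta\lambda-\tilde p)^2+80n\,\nu(p)+2\sqrt n(\vartheta\lambda-2\tilde p)\nu(\rho)-2\vartheta\sqrt n\,V\lambda .
\]
Here we used that $\lambda=0$ for $t\le3$. The third term is negligible. Since $\nu(p)\ge|\nu|^2$, the first two terms together with $\mathcal R$ are $\gtrsim\frac12\vartheta^2n\lambda^2+n\hc$.

Apply \eqref{eq:kin} to the fourth term. We have
\[
 |\nabla V|\le\sqrt{\hG}+C|\nu|/c,\quad|d\Psi^Td\Psi-1|\le C(\sqrt\chi+\chi),\quad|\sigma|\le C(\sqrt{\chi/n}+\chi/n).
\]
So $\sqrt n$ times the second line of \eqref{eq:kin} is negligible. Without the truncations, the first line and Lemma~\ref{lem:state} give exactly the assertion.

Truncating $w$ changes $n\mathcal L$ only where $|w|\ge1/20$. The change is at most $Cn\chi$, and in the outer region it is at most $C_0n(|dw|^2+n|w|^2)$. This is negligible by \eqref{eq:w}. Since $|\nabla^2\eta|\le C(n+\sqrt{nG})$, we have
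\begin{equation}\label{eq:Veta}
 |d(\rho V\eta)|\le C\bigl(\sqrt{n\hG}+n|\nu|\bigr).
\end{equation}
Truncating $\bar v$ therefore costs at most $C(n\chi+\chi\sqrt{n\hG})$, and only where $t>2$.
\end{proof}

\subsection{The comparison map}

Let $F$ be smooth, even and convex, with $F(s)=0.4c$ for $|s|\le0.3c$ and $F(s)=|s|$ for $|s|\ge c/2$. Consider the fold of $\Sph^n$ that moves latitude $\varphi=\arcsin x_0$ to $F(\varphi)$ along meridians. Put $j=F(\varphi)-|\varphi|\in[0,0.4c]$. Convexity gives $1-|F'|\ge2j/c$. So the differential of the fold has norm at most $\cos F/\cos\varphi\le1-cj/10$.

Let $\mathcal F:\R^{n+1}\to\Sph^n$ be smooth and $C_0$-Lipschitz, with $\mathcal F_0\ge c/4$, and equal to the fold of $y/|y|$ for $|y|\ge1/2$. Define
\begin{gather*}
 \Phi=\mathcal F\Bigl(\frac{\Psi+z}\rho\Bigr),\qquad\Xi_0=-\frac4{\rho F(4\Psi_0/\rho)},\qquad
 T_0=\max\{|d\Phi|_1-\Xi_0\Phi_0-1/r,\ \sqrt a\,n\},\\
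 \Theta=|\Xi_0|\,|\Psi_0+z_0|-1,\qquad E=\{|\Psi_0|\le c/4,\ \hc\le20\}.
\end{gather*}
Then $|\Xi_0|\le10/c$, and $\Xi_0=-1/|\Psi_0|$ where $|\Psi_0|\ge c/8$. The set $E$ does not meet the outer region. Since $n|z|^2\le C\hc$, we have $|\Theta|\le1_E+C\sqrt{\hc}$. In the outer region $|\Theta|\le C_0\sqrt\chi/\kappa$.

\begin{lemma}\label{lem:map}
We have $n^2+n\mathcal L(z)+2n\Theta-\kappa n1_E\gtrsim T_0^2$.
\end{lemma}

\begin{proof}
Write $Dz=L+L'$, where $L'=-\vartheta n^{-1/2}\,\mathcal T\bar v\otimes d(\rho V\eta)$ has rank at most one. By Lemma~\ref{lem:defect}(a) and \eqref{eq:Veta},
\[
 |L|^2\le C\hc+C\vartheta^2\hG/n,\qquad|L'|\le C\vartheta\min\{1,\sqrt{\chi/n}\}\bigl(\sqrt{\hG}+\sqrt n|\nu|\bigr).
\]
Put $\mathcal E=\hc+|L|^2+|L'|+|L'|^2/n$. For $t>2$, both $n\mathcal E$ and $n(1+\sqrt\chi)|L'|$ are negligible. The latter bounds $n|\langle d\Psi,L'\rangle|$ and $n|\langle D\Psi,L'\rangle|$ up to a constant.

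The matrix $B=D\Psi+L$ annihilates $\bx$, so $|B|_1\le\sqrt n|B|$. Suppose that $t>2$ and $\mathcal E\ge n/C$. Then every term in the assertion is $O(n\mathcal E)$, apart from $n\langle d\Psi,L'\rangle$, and we are done. We may thus assume that $t\le2$ or that $\mathcal E/n$ is small. In either case $1/2\le|\Psi+z|\le2$, and
\begin{equation}\label{eq:T0}
\begin{gathered}
 T_0\le\max\{T'+T''-j(cT'/10-10/c),\ \sqrt a\,n\},\\
 T'=\frac{\sqrt n|B|}{|\Psi+z|},\qquad T''=\frac{|L'|+1+\Theta}{|\Psi+z|}-\frac1r .
\end{gathered}
\end{equation}

For maps $f,f'$ of degree one,
\[
 \langle df,df'\rangle=\langle Df,Df'\rangle+(1+\varpi)f\cdot f'+f\cdot Df'(\bt)+f'\cdot Df(\bt).
\]
We also have $|\Psi\cdot D\Psi|\le C\sqrt\chi$. Moreover $r^2=1-\varpi+|\bt|^2+p^2\ge b$, and $1/r\ge(3-r^2)/2$. Expansion gives
\begin{align*}
 T'^2&\simeq n^2+n\bigl[\mathsf e(\Psi)+2\langle d\Psi,dz\rangle-\varpi-(n+1)(\sigma+2\Psi\cdot z)\bigr],\\
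 2nT''&\lesssim n\bigl[2\Theta-\varpi-(\sigma+2\Psi\cdot z)\bigr]+Cn1_E .
\end{align*}
For $t>2$ the remainders are $O(n\mathcal E+n\sqrt\chi|L'|)$. In the outer region, $\sigma$, $L'$ and $\Psi\cdot D\Psi$ vanish, and every remainder other than $np^2$ contains a factor $z$, $Dz$ or $\bt$. By \eqref{eq:w} and Lemma~\ref{lem:defect}(b), their sum is then at most $C_0\sqrt a\,n\hc$.

Next, $|T'-n|\le C\sqrt{n\mathcal E}$ and $|T''|\le C(1_E+\sqrt{\hc}+|L'|)$, with $C_0$ in place of $C$ in the outer region. So $2(T'-n)T''+T''^2\lesssim Cn1_E$, and
\[
 (T'+T'')^2\lesssim n^2+n\mathcal L(z)+2n\Theta+Cn1_E .
\]
If $\mathcal E/n$ is small, the first entry in \eqref{eq:T0} is the larger one, and its $j$-term is nonpositive. On $E$ we have $j\ge c/10$, so this term lowers $T_0^2$ by at least $n\kappa^2/C_0$. In the remaining case $t\le2$ and $\hc\ge n/C_0$. There $T_0\le C_0n$. The second entry and the $j$-term then cost at most $an^2+C_0n$, which is negligible.
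\end{proof}

\subsection{Cancelling the first order terms}

Lemmas~\ref{lem:last} and~\ref{lem:map} give
\begin{equation}\label{eq:mid}
 R_\mu(\hat h)-T_0^2\gtrsim\frac{R_g-n(n-1)}b+\hG+\tfrac12\vartheta^2n\lambda^2+n\hc+\kappa n1_E+\mathcal N,
\end{equation}
where
\[
 \mathcal N=\frac{2n}b(\lambda+\sigma)+2n\Psi\cdot z'-2\vartheta\sqrt n\dv_\mu V-2n(1+\Theta).
\]
We remove $\mathcal N$ by a vector field. On $\mathcal U=\{\hc\le20,\ |\Psi_0|\ge c/8\}$, put
\begin{gather*}
 \zeta=Z_0\Psi-e_0,\qquad J=\lambda Z_0+\sum_\alpha\zeta_\alpha Z_\alpha,\qquad P=\frac{Z_0}{\Psi_0}+P',\\
 P'=-\frac J{b\Psi_0}-\frac{\vartheta\sqrt n}\rho V+\frac{\sqrt n}\rho(1-\eta_2)\eta_5\chi^\flat\,\partial_0+\frac W{b\rho^2}.
\end{gather*}
Let $\psi$ be a product of standard cutoffs in $\hc$ and $|\Psi_0|/(c\rho)$, supported in $\mathcal U$ and equal to one on $\{\hc\le10,\ |\Psi_0|\ge c/4\}$. Define
\[
 Z=d\log(d\mu/dV_{\hat h})+\hat h(\psi P,\cdot).
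\]

\begin{lemma}\label{lem:drift}
There is $\delta_0>0$, independent of $K$, such that for the metric $\hat h$
\[
 R_Z+\Xi_0^2-2|d\Xi_0|-T_0^2\gtrsim\delta_0+\hG+\tfrac12\vartheta^2n\lambda^2+\tfrac12n\hc+\kappa n\psi\chi^\flat1_{4\le t\le5}+\tfrac12\kappa n1_E .
\]
\end{lemma}

\begin{proof}
Put $\mathcal D(P)=-2\dv_\mu P-|P|_{\hat h}^2+\Xi_0^2-2|d\Xi_0|$. We work first on $\mathcal U$. There the truncations are inactive, $\Theta=z_0/\Psi_0$, and $|dp|^2\le2|\nu|^2$. Lemma~\ref{lem:defect} gives
\[
 \sum|Z_\alpha-\nabla\Psi_\alpha|^2+|\zeta|^2+|Z_0\rho-\Psi_0|^2\le C\chi+o(1),\qquad|d\zeta|^2\le C(G+n\chi).
\]
Direct computation gives
\[
 \mathcal D(P)=\frac{2n\bar q_0}{\Psi_0}-\frac2{\Psi_0}\dv_\mu(\Psi_0P')+\frac{(|d\Psi_0|-1)^2}{\Psi_0^2}-\Bigl|P'+\frac{Z_0-\nabla\Psi_0}{\Psi_0}\Bigr|^2-P(p)^2 .
\]
By \eqref{eq:q}, the first term is $\simeq2n-2nw_0/(a\Psi_0)$. The last two terms are $\gtrsim-Cn(1-\eta_2)\eta_5\chi^\flat-C|W|$. We now take the four summands of $P'$ in the divergence term.

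Apply \eqref{eq:kin} to $Z_0$, and use $\dv_\mu Z_\alpha=-n\bar q_\alpha$. This gives
\begin{multline*}
 \dv_\mu J=-n\lambda\bar q_0+n(\Psi_0-\bar q_0)-n\sigma Z_0\rho+n\zeta\cdot(\Psi-\bar q)\\
 +\sum(Z_\alpha-\nabla\Psi_\alpha)(\zeta_\alpha)+O(\sqrt{\chi G}).
\end{multline*}
Thus $\dv_\mu J=-n\Psi_0(\lambda+\sigma)+nw_0/a$, with an error at most $Cn^{-1/2}(G+n\chi+n\lambda^2)+o(1)$. This error is negligible after division by $\Psi_0$. So the first summand contributes
\[
 -\frac{2n}b(\lambda+\sigma)+\frac{2nw_0}{ab\Psi_0}.
\]
The second contributes
\[
 2\vartheta\sqrt n\Bigl(\dv_\mu V+\frac{V\Psi_0}{\Psi_0}-V\rho\Bigr)\simeq2\vartheta\sqrt n\dv_\mu V+\frac{2nz_0'}{\Psi_0}-2n\Psi\cdot z' .
\]
Since $1/(ab)-1/a=1$, these two contributions and $2n\bar q_0/\Psi_0$ sum to $-\mathcal N$, up to negligible terms.

For the third summand, $\dv_\mu(\partial_0/\rho)=-(n+1)x_0\le-\kappa\sqrt n$ and $\partial_0\eta_5\le0$. Also $|d\chi^\flat|\le C(\sqrt{\chi^\flat G}+\sqrt n\chi^\flat)$, and the derivative of $\eta_2$ gives a negligible term. So this summand contributes $\gtrsim\frac32\kappa n(1-\eta_2)\eta_5\chi^\flat$. The fourth contributes at least $-2b^{-1}\dv_gW-C|W|/c$. Hence on $\mathcal U$,
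\begin{equation}\label{eq:good}
 \mathcal D(P)+\mathcal N\gtrsim\kappa n\chi^\flat1_{4\le t\le5}-(2\dv_gW+n|W|_g)/b .
\end{equation}

It remains to cut off. We have
\[
 \mathcal D(\psi P)\ge\psi\mathcal D(P)+(1-\psi)\mathcal D(0)-2|P||d\psi| .
\]
A point with $\psi<1$ lies in $E$ or has $\hc\ge10$. We use the bounds
\begin{gather*}
 |d\Xi_0|\le C(1+\sqrt\chi)/c^2,\qquad|\dv_\mu V|\le C\sqrt n\,(|\lambda|+\sqrt{\hc}),\\
 |d\psi|\le C\bigl(\sqrt{\hG}+\sqrt n\bigr),\qquad|P|\le C(1+|\lambda|)/c+C\sqrt n\,1_{t>2}\quad\text{on }\mathcal U .
\end{gather*}
They show that at such a point
\[
 (1-\psi)(\mathcal D(0)+\mathcal N)-2|P||d\psi|\gtrsim-2n-C'n1_E .
\]
Also $R_g-n(n-1)\ge-2$ by \eqref{eq:W}. These losses are smaller than $\frac12n\hc+\frac12\kappa n1_E-1$. Combining this with \eqref{eq:mid}, \eqref{eq:good} and the strict inequality in \eqref{eq:W} proves the lemma.
\end{proof}

\subsection{Absorbing the errors}

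Define
\[
 \theta=\Lambda\sqrt n\,(1-\eta_1)-\frac{\sqrt a}c\,\eta_1,\quad\Xi_1=\frac{\theta\hc}\rho,\quad\Xi=\Xi_0+\Xi_1,\quad
 T=\max\{T_0-\Xi_1\Phi_0,\ T_0/2\}.
\]
Since $\hat h\ge h$, this $T$ is admissible in Proposition~\ref{prop:cone} for the metric $\hat h$.

\begin{lemma}\label{lem:int}
Inequality \eqref{eq:int} holds for $\hat h$.
\end{lemma}

\begin{proof}
Put $\Delta=\Xi^2-\frac12\Xi_+^2-\Xi_0^2+T_0^2-T^2$. Suppose that $\theta\ge0$. Since $\Phi_0\ge c/4$, we have $T_0^2-T^2\ge T_0\min\{c\Xi_1/4,T_0/2\}$. If the second entry is the smaller, then $\Xi_1^2/4\ge T_0c\Xi_1/4$. Using $T_0\ge\sqrt a\,n$ and $|\Xi_0|\le10/c$, we obtain
\begin{equation}\label{eq:hardy}
 \Delta\ge\tfrac18\sqrt a\,\kappa\sqrt n\,\theta\hc+\tfrac14\theta^2\hc^2 .
\end{equation}
If $\theta<0$, we are in the outer region. There $T_0\le C_0n$ and $\Phi_0\le\min\{1/2,C_0(c+|w|)\}$. Hence
\[
 \Delta\ge\tfrac34\Xi_1^2-C_0n(c+|w|)|\Xi_1|\ge-C_0\sqrt a\,n\hc,
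\]
which is negligible. By \eqref{eq:dhc},
\[
 2|d\Xi_1|_{\hat h}\le\tfrac14\hG+C\Lambda\sqrt n\,\theta_+\hc+\frac{C\Lambda}\kappa n\bigl(\hc+(\chi^2+\chi^\flat)1_{4\le t\le5}\bigr).
\]

Add these estimates to Lemma~\ref{lem:drift}. Fix $a$ and $\vartheta$ so that, for large $\kappa$, the sum of all negligible terms satisfies \eqref{eq:neg} with $\delta=1/10$. Then fix $\Lambda$ with $\Lambda^2\ge4(C'+1)$, and take $\kappa$ large. Half of the first term in \eqref{eq:hardy} absorbs $C\Lambda\sqrt n\,\theta_+\hc$. For $t>2$ we have $\theta=\Lambda\sqrt n$, so the rest of \eqref{eq:hardy} absorbs all multiples of $n\hc$ and $n\hc^2$. The error $C\Lambda n\chi^\flat/\kappa$ is absorbed by $\kappa n\psi\chi^\flat$ where $\psi=1$, and by $n\hc/10+\kappa n1_E/2$ elsewhere. What remains is at least $\delta_0-o(1)$, which is positive for large $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strict}]
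It remains to treat the boundary. There $\Phi=\mathcal F(x+\mathcal Tw)$ is within angle $0.11$ of $x$. Since $\Phi$ takes values in the open hemisphere, its degree over $e_0$ is the number of boundary components. Put
\[
 \bn=\bn^0\cos\gamma+x\sin\gamma,\qquad\tan\gamma=-\frac{\Phi\cdot\bn^0}{\Phi\cdot x}.
\]
Then $\Phi\cdot\bn=0$, $\bn_0\le-9/10$, and $|\gamma|\le C_0|w|$.

On the boundary $\lambda=0$ and $\bn^\flat(Z_\alpha)=\bn_\alpha^0$. Hence $\bn^\flat(J)=\zeta\cdot\bn^0=0$. Since $\bn^0_0<0$, Lemma~\ref{lem:H} gives
\begin{multline*}
 H_Z+\Xi\bn_0\ge\tfrac12\mathsf k(n-1+|Dx|_\partial^2)-n\,\bn^0\cdot w-\sin\gamma-\frac{\gamma^2}c\\
 +\frac{9\sqrt a}{10c}\hc+\psi\langle W,N\rangle_g-o(1)(1+\chi).
\end{multline*}
On the other side, $d\bn=\mathsf k'Dx+\bn'\otimes d\gamma$. Here $\mathsf k'=\mathsf k\cos\gamma+\sin\gamma$, and $\bn'$ is a unit vector orthogonal to the image of $Dx$.

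Suppose that $|w|\le c/10$. Then $\Phi=(x+w)/|x+w|$. So $\gamma=-\bn^0\cdot w+O(|w|^2)$, $|d\gamma|\le C_0(|dw|+|w|)$, and $\mathsf k'\ge c/2$. Since $d\bn$ has rank at most $n-1$,
\[
 |d\bn|_1\le\tfrac12\mathsf k'(n-1+|Dx|_\partial^2)+|d\gamma|^2/c .
\]
Moreover $\bigl||Dx|^2_\partial-(n-1)\bigr|\le C_0\sqrt{n\chi}$. The terms linear in $\gamma$ cancel, since $n\gamma-\gamma-(n-1)\gamma=0$. By \eqref{eq:w}, the remaining errors are at most $C_0(a/c+\sqrt a)\chi$.

If $|w|\ge c/10$, use instead $|d\bn|_1\le(\mathsf k+|\gamma|)|Dx|_1+C_0$. The errors are then at most $C_0n|w|\le C_0a\chi/c$.

In both cases, for small $a$ and large $\kappa$,
\[
 H_Z+\Xi\bn_0-|d\bn|_1\ge\frac{\sqrt a}{2c}\hc+\psi\langle W,N\rangle_g-o(1).
\]
This is positive for large $K$, because $\psi=1$ at boundary points with $\hc\le10$. Thus \eqref{eq:bdry} holds. Together with Lemma~\ref{lem:int}, it contradicts Proposition~\ref{prop:cone}.
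\end{proof}

\section{Equality and the topology of the fill-in}\label{sec:eq}

We prove Theorem~\ref{thm:main} with $C_*=\kappa^2$. We use the familiar principle that a metric whose scalar curvature cannot be increased is static; compare \cite{Cor}. If $\cos r\ge\kappa^2/\sqrt n$, then $n\ge\kappa^4$ and $\cos r\ge8c$. Glue the round annulus $\{c\le x_0\le\cos r\}$ to the fill-in $M$. This gives a manifold $X$ with a continuous, piecewise smooth metric $g$. Brackets denote the jump across $\Sigma$, inside minus outside, so that $[H]\ge0$.

Fix a closed ball $B\subset\operatorname{int}M$ and a smooth background metric $g_1$ on $X$. Choose a function $f$ that is maximal on $\partial X$ and has all its critical points in $\operatorname{int}B$. For a smooth metric $g'$ with $g/2\le g'\le2g$, put
\[
 W=\frac{dV_{g_1}}{dV_{g'}}\,e^{-Lf}\nabla_{g_1}f .
\]
For large $L$, the function $2\dv_{g'}W+n|W|_{g'}$ is negative outside $B$, with bounds independent of $g'$. Apply Proposition~\ref{prop:strict} to small multiples of $W$. We obtain a constant $K_1$ such that, for small $\epsilon>0$, no such $g'$ that is round on $\{x_0\le7c\}$ satisfies
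\begin{equation}\label{eq:robust}
 R_{g'}>n(n-1)-\epsilon\ \text{ on }X,\qquad R_{g'}>n(n-1)+K_1\epsilon\ \text{ on }B .
\end{equation}
The same is true for metrics $C^0$-close to $g$ that have a corner along $\Sigma$ with $[H]>0$. Indeed, the construction of \cite[Theorem~5]{BMN} smooths such a corner with an arbitrarily small loss of scalar curvature and an arbitrarily small change in $C^0$.

Consider continuous, piecewise smooth variations of $g$ that vanish on $\{x_0\le7c\}$. Some such variation strictly increases $[H]$ everywhere. Since $B$ was arbitrary, \eqref{eq:robust} first gives $R_g\equiv n(n-1)$. It also gives $\delta>0$ such that no variation satisfies
\[
 \dot R>-\delta\ \text{ on }X,\qquad\dot R>1\ \text{ on }B,\qquad[\dot H]>-\delta\ \text{ on }\Sigma_0=\{[H]=0\}.
\]
By the Hahn--Banach theorem, there are nonnegative measures $V_-$ on $M$, $V_+$ on the annulus $\{7c\le x_0\le\cos r\}$, and $V_\Sigma$ on $\Sigma_0$, such that $V_-(B)>0$ and
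\[
 \int\dot R\,dV_-+\int\dot R\,dV_++2\int[\dot H]\,dV_\Sigma=0
\]
for all variations.

Interior variations show that $V_\pm$ solve the static equation $\nabla^2V+Vg=V\mathring\Ric$. So they are smooth, and they extend smoothly to $\Sigma$ by the resulting differential equation along geodesics. Variations vanishing to second order on $\Sigma$ show that $V_\pm$ have no part concentrated there. Let $\mathrm{II}$ be the second fundamental form of $\Sigma$. On each side, Green's formula for a static potential reads
\[
 \int V\dot R+2\int_{\partial}V\dot H=-\int_\partial\langle V\,\mathrm{II}-(\partial_NV)g_\Sigma,\dot g\rangle .
\]
The variation of $g_\Sigma$ and the two variations of the mean curvature can be prescribed independently. Hence
\[
 V_-=V_+=V_\Sigma,\qquad V[\mathrm{II}]=[\partial_NV]\,g_\Sigma\qquad\text{on }\Sigma .
\]
Since $V_\Sigma$ is supported in $\Sigma_0$, taking the trace gives $[\partial_NV]=0$.

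The potential $V_+$ is the restriction of a linear function. It is not zero, since otherwise $V_-$ would have zero Cauchy data and vanish. So $V\ne0$ on a dense subset of $\Sigma$, and $[\mathrm{II}]=0$. The Gauss and Codazzi equations now give $\mathring\Ric(N,\cdot)=0$ on $\Sigma$. Since $\mathring\Ric$ is divergence free,
\[
 \int_MV|\mathring\Ric|^2=\int_\Sigma\mathring\Ric(\nabla V,N)=0 .
\]
The maximum principle gives $V>0$ in $\operatorname{int}M$, so $M$ is Einstein.

Finally, glue $M$ to $\Sph^n\setminus\operatorname{int}D_r$. The result is a closed $C^{1,1}$ Einstein manifold. It is analytic in harmonic coordinates \cite{DK}, and therefore has constant curvature one. Its volume exceeds half that of $\Sph^n$, so it is $\Sph^n$. Thus $M$ is isometric to $D_r$, and Theorem~\ref{thm:main} is proved.\qed

\end{document}
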